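\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Multiply warped Ricci flow through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

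\begin{center}\textbf{Abstract:}\end{center}
Outside of K\"ahler geometry, constructions of Ricci flow through singularities have relied on a description of the singularities. We give a construction that needs none. It applies in every dimension, with no curvature assumption, to closed multiply warped products with positive Einstein fibres over a base of dimension at most two. These include all $\mathrm{SO}(n-1)$-invariant metrics on $\mathbb S^n$ for $n\geq4$. We continue the flow through all of its singularities until it becomes extinct. The continuation keeps the initial lower bounds on scalar curvature and on Perelman's entropy, and the conjugate heat flow loses no mass to its singular set. In dimension four, its curvature is square integrable against the conjugate heat flow.

\section{Introduction}

A family of Riemannian metrics $g(t)$ on a closed manifold $M^n$ is a Ricci flow if
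\[
\partial_tg=-2\Ric(g).
\]
Solutions often become singular at a finite time $T$, and a basic problem is to continue them. The natural object to look for is a \emph{Ricci flow spacetime} \cite{KL17}. This is an $(n+1)$-manifold $\cM$ with a time function $t$, a vector field $\partial_t$ satisfying $\partial_tt=1$, and metrics on the level sets $\cM_t$ satisfying $L_{\partial_t}g=-2\Ric$. The slices may be incomplete, disconnected or empty. The content of an existence theorem therefore lies in the estimates that hold up to the singular set.

This problem motivates the study of symmetric Ricci solitons in \cite{Don25}, since shrinkers model the formation of singularities and expanders model their resolution. A classification of the four-dimensional cohomogeneity one shrinkers has since been announced \cite{Cla26}. Here we address the continuation problem itself. Flows through singularities have been constructed:
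\begin{itemize}
\item in dimension three \cite{Per03,KL17}, where they are unique \cite{BK22};
\item under positive isotropic curvature, in a range of dimensions \cite{Ham97,CZ06,Bre19};
\item for K\"ahler metrics on projective varieties \cite{ST17};
\item for $\mathrm{SO}(n)$-invariant metrics in dimension $n$ \cite{ACK12,BHZ22}; and
\item out of certain prescribed singularities \cite{Car17,GS18,KO26}.
\end{itemize}
Apart from the K\"ahler case, each of these starts from a model of the high curvature region. No list of such models is known for the following class.

\begin{definition}\label{def}
Let $(F_k,g_k)$, $1\le k\le p$, be closed connected manifolds of dimension $m_k\geq2$ with $\Ric(g_k)=(m_k-1)g_k$, and put $F=\prod F_k$. Let $\Omega$ be the interior of a compact connected manifold with corners $\overline\Omega$ of dimension $1$ or $2$. A closed smooth Riemannian manifold $(M,g)$ is \emph{multiply warped} if it has an open dense subset $M_{reg}=\Omega\times F$ on which
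\begin{equation}\label{warp}
g=h+\sum_kr_k^2\,g_k,
\end{equation}
where $h$ is a metric and the $r_k$ are positive functions on $\Omega$. The boundary $\partial\Omega$ may be empty. On each of its faces exactly one $r_k$ vanishes, the corresponding $F_k$ is the unit sphere, and $M$ is obtained from $\overline\Omega\times F$ by collapsing these spheres. We write
\[
\rho=\min_kr_k,\qquad m_*=\min_km_k.
\]
\end{definition}

The Ricci flow preserves this class. Even over an interval, it contains flows with Ricci-flat cone singularities and arbitrarily large polynomial blow-up rates \cite{Sto19}. The conical shrinkers of Angenent and Knopf, which have several continuations \cite{AK22}, are also of the form \eqref{warp}. Over a surface, singularity formation without singular orbits is studied in \cite{IKMS25}. With singular orbits, we know of no classification of the $\mathrm{SO}(3)$-invariant shrinkers even in dimension four.

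For $\int w^2=1$ and $\tau>0$, Perelman's entropy \cite{Per02} is
\[
\cW(g,w,\tau)=\int\big(\tau(4|\nabla w|^2+Rw^2)-w^2\log w^2\big)dV-\frac n2\log(4\pi\tau)-n,
\]
and $\mu(g,\tau)$ is its infimum over $w$. Our main result is the following.

\begin{theorem}\label{main}
Let $(M,g_0)$ be multiply warped, let $T$ be the first singular time of its Ricci flow, and let $R_0=\min R(g_0)$. There are a finite time $T'\geq T$ and a Ricci flow spacetime $\cM$ over $[0,T')$, of the form \eqref{warp}, with the following properties.
\begin{enumerate}
\item The part of $\cM$ with $t<T$ is the smooth Ricci flow on $M_{reg}\times[0,T)$.
\item The set $\{\rho\geq\delta,\ t\le T'-\delta\}$ is compact for every $\delta>0$. Moreover $|\nabla r_k|\le C$ and
\[
|\nabla^l\Rm|\le C_l\big(\rho^{-2}+(T'-t)^{-1}\big)^{1+l/2}\qquad\text{for all }l\ge0.
\]
\item We have $R\geq R_0$ and $\Vol(\cM_t)\le e^{-R_0t}\Vol(M,g_0)$, and $\Vol(\cM_t)\to0$ as $t\to T'$.
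\item For all $t$, all $\tau>0$ and all $w\in C_c^\infty(\cM_t)$ with $\int w^2=1$,
\[
\cW(g(t),w,\tau)\geq\mu(g_0,t+\tau).
\]
In particular, $\cM$ is $\kappa$-noncollapsed below scale $1$ for some $\kappa>0$.
\item Every probability density in $C_c^\infty(\cM_{t_1})$ is the final value of a solution $v\ge0$ of the conjugate heat equation on $\{t\le t_1\}$ that has mass one on every slice and satisfies
\[
\int_0^{t_1}\!\!\int_{\cM_t}\big(|\Ric|^2+\rho^{-q}\big)v\,dV\,dt<\infty\qquad\text{for all }q<m_*+1.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Property 2 says that nothing is discarded: before the extinction time, $\cM$ is incomplete only where a fibre collapses to a point. In particular, an open subset of $M_{reg}$ on which the curvature stays bounded as $t\to T$ survives beyond $T$. Property 5 says that, as measured by the conjugate heat flow, the set $\{\rho=0\}$ has codimension at least $m_*+1$.
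\end{remark}

When $m_*\geq3$, properties 2 and 5 give $\Rm\in L^s(v\,dV\,dt)$ for all $s<2$. This is the integrability that corresponds to the codimension four singular sets of Bamler's theory \cite{Bam20}. In dimension four we may have $m_*=2$, and a further argument is needed.

\begin{theorem}\label{four}
If $n=4$, then the solutions in property 5 satisfy $\int_0^{t_1}\!\int_{\cM_t}|\Rm|^2v\,dV\,dt<\infty$.
\end{theorem}

For $n\ge4$, a metric on $\mathbb S^n$ or $\mathbb S^2\times\mathbb S^{n-2}$ invariant under the standard cohomogeneity two action of $\mathrm{SO}(n-1)$ is multiply warped, by Schur's lemma. This gives the following.

\begin{corollary}
Let $n\geq4$. Every $\mathrm{SO}(n-1)$-invariant metric on $\mathbb S^n$ or $\mathbb S^2\times\mathbb S^{n-2}$ admits a Ricci flow through singularities as in Theorem \ref{main}, with $\Rm\in L^s(v\,dV\,dt)$ for all $s<2$.
\end{corollary}

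\begin{remark}
Our flows are weak solutions, and we prove less about them than is known in dimension three. We do not claim uniqueness, which \cite{AK22} suggests is false. After time $T$ we do not show that the metric extends smoothly across any part of $\{\rho=0\}$. Circle fibres, and the $\mathrm{SU}(2)$-invariant metrics with non-round orbits in \cite{Don25}, are not covered.
\end{remark}

In place of surgery, we add a term to the flow that slows the collapse of a fibre once its radius is below $\eps$. It imitates a flux through the fibre, which is known to support a long throat \cite{CHS91}. The new term costs an error of size about $\eps^{-2}$ in the monotonicity formulae. The key point is that $r_k^{-1/2}$ is, up to a factor depending on time, a strict supersolution of the heat equation. The conjugate heat flow therefore rarely visits the region where the equation was changed, and the total error is $O(\eps^{1/2})$, whatever the singularities look like.

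We introduce the regularized flow and the supersolution in \S2, and prove the monotonicity formulae in \S3. In \S4 we replace singular orbits by thin necks. Theorem \ref{main} is proven in \S5 and Theorem \ref{four} in \S6.

\section{The regularized flow}

In this section we define the approximating equation and prove the two pointwise estimates on which the construction rests. Throughout, $u_k=\log r_k$, $\Box=\partial_t-\Delta_g$, and $K$ is the Gauss curvature of $h$, taken to be zero if the base is a curve.

\subsection{The equations}

The components of the curvature tensor of \eqref{warp} are
\begin{equation}\label{curv}
K,\qquad-\frac{\nabla_h^2r_k}{r_k},\qquad\frac{\Rm(g_k)-|\nabla r_k|^2\,\mathrm{Id}}{r_k^2},\qquad-\frac{\langle\nabla r_k,\nabla r_l\rangle}{r_kr_l}\quad(k\neq l).
\end{equation}
The Ricci tensor is $Kh-\sum m_k\nabla_h^2r_k/r_k$ on the base, and has the eigenvalue $(m_k-1)r_k^{-2}-\Delta_gu_k$ on $F_k$. Hence the Ricci flow satisfies $\Box u_k=-(m_k-1)r_k^{-2}$, and $T<\infty$.

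Fix a smooth nondecreasing function $\theta_1$ that equals $0$ on $(-\infty,-1]$ and $1$ on $[0,\infty)$. For $\eps>0$, put $\theta(u)=\theta_1(u-\log\eps)$ and define $y=y(u)$ by
\[
y'=-2\theta y,\qquad y=e^{-2u}\ \text{ for }u\geq\log\eps.
\]
Then $y$ is nonincreasing, $y\le\min(e^{-2u},C\eps^{-2})$, and $|y^{(l)}|\le C_ly$. The \emph{$\eps$-flow} on $N=\Sigma\times F$, where $\Sigma$ is a closed connected base, is
\begin{equation}\label{flow}
\partial_tg=-2\Ric+2H,\qquad H=\sum_k\eta_k\,r_k^2g_k,\qquad\eta_k=(m_k-1)\big(e^{-2u_k}-y(u_k)\big)\geq0.
\end{equation}
It is the Ricci flow wherever $\rho\geq\eps$, and it satisfies
\begin{equation}\label{boxu}
\Box u_k=-(m_k-1)y(u_k).
\end{equation}
We regard the Ricci flow on $M$ as the case $\eps=0$, with $\theta=1$ and $y=e^{-2u}$.

As in \cite{LS14}, pulling back by the flow of $-\sum m_k\nabla u_k$ turns \eqref{flow} into
\begin{equation}\label{list}
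\partial_th=-2Kh+2\sum_km_k\,du_k\otimes du_k,\qquad\partial_tu_k=\Delta_hu_k-(m_k-1)y(u_k).
\end{equation}
This is the system of List and M\"uller \cite{Lis08,Mul12} with a flat target and an additional term of order zero. It has short-time solutions by DeTurck's trick.

\subsection{The gradient estimate and the barrier}

Bounds for $|\nabla r_k|$ along the Ricci flow are well known \cite{AK04,Car17}. We need a sharp form that holds uniformly in $\eps$.

\begin{lemma}\label{grad}
Let $\eps\geq0$ and $A>0$. The inequality
\begin{equation}\label{gradeq}
|\nabla u_k|^2\le y(u_k)+A
\end{equation}
is preserved by the $\eps$-flow.
\end{lemma}

\begin{proof}
Drop the index $k$. Fix $c>1$ and set $Y=cy(u)$ and $Z=Y+A$. Initially $|\nabla u|^2<Z$. When $\eps=0$, this strict inequality also holds near $\{r=0\}$ on compact time intervals, since $|\nabla u|^2-r^{-2}$ is bounded by \eqref{curv}.

Consider a first point where $|\nabla u|^2=Z$. There $\nabla^2u$ has the eigenvalue $Z'/2=-\theta Y$ in the direction $\nabla u$, and the eigenvalue $|\nabla u|^2$ with multiplicity $m$ along the fibre. So $|\nabla^2u|^2\geq\theta^2Y^2+mZ^2$. Since $H(\nabla u,\cdot)=0$, Bochner's formula gives
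\[
\Box|\nabla u|^2=-2|\nabla^2u|^2+4(m-1)\theta y|\nabla u|^2.
\]
Also $\Box Z=2(m-1)\theta yY-Z''|\nabla u|^2$, and $Z''\le4\theta^2Y$ because $\theta'\ge0$. Therefore
\[
0\le\Box(|\nabla u|^2-Z)\le-2mZ^2+2\Big(\theta^2+\frac{(m-1)\theta}c\Big)(2YZ-Y^2)\le-2m(Z-Y)^2<0,
\]
a contradiction. Now let $c\to1$.
\end{proof}

We fix $A>0$ such that $g_0$ satisfies $|\nabla r_k|^2\le1+Ar_k^2$ for all $k$. All flows below satisfy \eqref{gradeq} with this $A$. By \eqref{boxu}, $\max r_k$ does not increase, so $r_k$ and $|\nabla r_k|$ are uniformly bounded. Combining \eqref{boxu} and \eqref{gradeq} gives the barrier
\begin{equation}\label{barrier}
\Box\big(e^{\alpha^2At}r_k^{-\alpha}\big)\geq\alpha(m_k-1-\alpha)\,y(u_k)\,e^{\alpha^2At}r_k^{-\alpha},\qquad0<\alpha<m_k-1.
\end{equation}
This is where $m_k\geq2$ is essential. We define
\[
\Psi=e^{At/4}\sum_kr_k^{-1/2},\qquad U=\sum_k2m_k\int_{u_k}^\infty\eta_k(u)\,du,\qquad E=\tr H-U.
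\]
Both $U$ and $E$ vanish where $\rho\ge\eps$. The function $E$ is the error that appears in \S3.

\begin{lemma}\label{error}
We have $0\le E\le16n^2\eps^{1/2}\,\Box\Psi$.
\end{lemma}

\begin{proof}
A fibre with $r_k<\eps$ contributes to $E$ the amount
\[
m_k(m_k-1)\Big(\eps^{-2}-y(u_k)+2\int_{u_k}^{\log\eps}y\Big)=2m_k(m_k-1)\int_{u_k}^{\log\eps}(1-\theta)y.
\]
This is nonnegative and at most $2n^2y(u_k)\log(\eps/r_k)\le4n^2y(u_k)(\eps/r_k)^{1/2}$. Now apply \eqref{barrier} with $\alpha=1/2$.
\end{proof}

\section{Monotonicity formulae}

This section adapts to \eqref{flow} the entropy formula of Perelman \cite{Per02} and the formulae of Streets \cite{Str22} for Ricci flow coupled to differential forms. In particular, the auxiliary function $\varphi$ below is the analogue of the dilaton in \cite{Str22}.

Write $S=\Ric-H$, so that $\partial_tg=-2S$. Since $\partial U/\partial u_k=-2m_k\eta_k$, we have
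\begin{equation}\label{Uid}
\partial_tU=2\langle H,S\rangle,\qquad\dv H=-\sum_km_k\eta_k\nabla u_k=\tfrac12\nabla U.
\end{equation}
The conjugate heat equation is $\partial_tv=-\Delta v+(\tr S)v$. Its solutions satisfy $\frac d{dt}\int\psi v=\int(\Box\psi)v$ for every smooth function $\psi$.

\begin{lemma}\label{entropy}
Let $v>0$ be a solution of mass one of the conjugate heat equation along an $\eps$-flow, and let $\tau>0$ satisfy $\tau'=-1$. Then
\[
\frac d{dt}\Big(\cW(g,\sqrt v,\tau)-\tau\int Uv\Big)\geq-\int Ev\geq-16n^2\eps^{1/2}\frac d{dt}\int\Psi v.
\]
\end{lemma}

\begin{proof}
Write $v=e^{-f}$ and $S_f=S+\nabla^2f$. We do not assume that $f$ is constant on the fibres. Perelman's first variation formula gives
\[
\frac d{dt}\int(R+|\nabla f|^2)v=2\int\langle S_f,S_f+H\rangle v.
\]
Let $\nabla^k$ and $\Delta_k$ be the gradient and Laplacian of $(F_k,r_k^2g_k)$. The trace of $\nabla^2f$ along $F_k$ is $\Delta_kf+m_k\langle\nabla u_k,\nabla f\rangle$. Hence, by \eqref{Uid} and integration by parts along the fibres,
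\[
\frac d{dt}\int Uv=\int\big(2\langle H,S\rangle-\langle\nabla U,\nabla f\rangle\big)v=2\int\langle H,S_f\rangle v-2\sum_k\int\eta_k|\nabla^kf|^2v.
\]
So $\mathcal F=\int(R-U+|\nabla f|^2)v$ satisfies $\mathcal F'\geq2\int|S_f|^2v$.

Put $P=\int(\tr S_f)v=\int(\tr S+|\nabla f|^2)v$. Then $\mathcal F=P+\int Ev$ and $\frac d{dt}\int fv=-P$. The quantity in the lemma is $\tau\mathcal F+\int fv-\frac n2\log(4\pi\tau)-n$, so its derivative is at least
\[
2\tau\int|S_f|^2v-2P+\frac n{2\tau}-\int Ev=2\tau\int\Big|S_f-\frac g{2\tau}\Big|^2v-\int Ev.
\]
The second inequality is Lemma \ref{error}.
\end{proof}

For a function $\varphi$, let $R^\varphi=R+2\Delta\varphi-|\nabla\varphi|^2$ be the weighted scalar curvature.

\begin{lemma}\label{scalar}
Let $\varphi$ be a function on the base that solves $\Box\varphi=E$, and let $\cR=R^\varphi-U$. Then
\[
\Box\cR=2|S+\nabla^2\varphi|^2,\qquad\frac d{dt}\int e^{-\varphi}dV=-\int\cR\,e^{-\varphi}dV.
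\]
\end{lemma}

\begin{proof}
Let $\dv_\varphi$ and $\Delta_\varphi$ be the divergence and Laplacian for the measure $e^{-\varphi}dV$. The first variation of $R^\varphi$ is
\[
\dot R^\varphi=\dv_\varphi\dv_\varphi\dot g-\langle\dot g,\Ric+\nabla^2\varphi\rangle-2\Delta_\varphi\big(\tfrac12\tr\dot g-\dot\varphi\big).
\]
Pull back by the flow of $-\nabla\varphi$, which preserves the form \eqref{warp}. Then $\dot g=-2S_\varphi$, where $S_\varphi=S+\nabla^2\varphi$, and $\dot\varphi=\Delta\varphi-|\nabla\varphi|^2+E$. It follows that $\frac12\tr\dot g-\dot\varphi=-\cR$.

The weighted Bianchi identity $\dv_\varphi(\Ric+\nabla^2\varphi)=\frac12\nabla R^\varphi$, together with \eqref{Uid} and $H(\nabla\varphi,\cdot)=0$, gives $\dv_\varphi S_\varphi=\frac12\nabla\cR$. Thus
\[
\dot R^\varphi=\Delta_\varphi\cR+2|S_\varphi|^2+2\langle H,S_\varphi\rangle.
\]
The last term is $\dot U$, and undoing the pullback gives the first formula. For the second, $\partial_t(e^{-\varphi}dV)=-(R-U+\Delta\varphi)e^{-\varphi}dV$, and we integrate by parts.
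\end{proof}

\section{Removing the singular orbits}

The $\eps$-flow requires a closed base. In this section we replace the singular orbits of $M$ by thin necks, at an arbitrarily small cost. The bending is in the spirit of Gromov and Lawson \cite{GL80}, except that we leave the base metric unchanged and absorb the negative curvature in a weight.

Let $I$ be the set of $k$ for which $r_k$ vanishes somewhere. The fixed set of $\prod_{k\in I}\mathrm{SO}(m_k)$ in $M$ is $\Sigma\times\prod_{k\notin I}F_k$, where $\Sigma$ is the closed manifold formed from $2^{|I|}$ reflected copies of $\overline\Omega$. The metric $h$ extends smoothly to $\Sigma$. So does each $r_k$, as a function that is odd across its own faces and even across the others. Since \eqref{curv} is bounded,
\begin{equation}\label{smooth}
\nabla^2r_k=O(r_k),\qquad|\nabla r_k|^2=1+O(r_k^2),\qquad\langle\nabla r_k,\nabla r_l\rangle=O(r_kr_l)\quad(k\neq l)
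\end{equation}
on $\Sigma$. We regard $R(g)$ as a function on $\Sigma$ by reflection, and set $N=\Sigma\times F$.

\begin{lemma}\label{open}
Let $(M,g)$ be multiply warped, with $|\nabla r_k|^2\le1+Ar_k^2$. For small $a>0$ there are a metric $g_a=h+\sum s_k^2g_k$ on $N$ and a function $\varphi_a$ on $\Sigma$ such that, as $a\to0$:
\begin{enumerate}
\item $|\nabla s_k|^2\le1+As_k^2$ and $\max s_k=\max r_k$, and the sets $\{\rho>C_na\}$ in $(N,g_a)$ and $(M,g)$ coincide isometrically;
\item $R^{\varphi_a}(g_a)\geq R(g)-o(1)$, $\ -2a^{1/4}\sum s_k^{-1/2}\le\varphi_a\le0$, and $\int_Ne^{-\varphi_a}dV\to\Vol(M,g)$;
\item for fixed $\Lambda$ and $\tau_0$, we have $\cW(g_a,w,\tau)\geq\mu(g,\tau)-o(1)$, uniformly over $\tau\in(0,\tau_0]$ and over $w$ with $\int w^2=1$ and $\int\rho^{-1/2}w^2\le\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $I$ is empty, take $g_a=g$ and $\varphi_a=0$. Otherwise we proceed in three steps. Constants may depend on $g$, $\Lambda$ and $\tau_0$, but not on $a$.

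\textbf{Step 1: The metric.} Choose a smooth convex function $\Phi:\mathbb R\to[1,\infty)$ with
\[
\Phi(x)=1\ \text{ for }x\le-C_n,\qquad\Phi(x)=x\ \text{ for }x\geq C_n,\qquad\Phi\Phi''\le\frac1{8n}.
\]
Such a function exists because $2\Phi\Phi''$ is the derivative of $(\Phi')^2$ with respect to $\log\Phi$. Indeed, one bends the constant function slightly, lets the slope increase slowly to $1$, and then translates.

Set $s_k=a\Phi(r_k/a)$ for $k\in I$, and $s_k=r_k$ otherwise. Where $r_k\geq0$, the gradient bound follows from $\Phi'\le1$ and $s_k\geq r_k$. Where $r_k<0$, it follows for small $a$ from $\Phi'(0)<1$. This proves 1.

\textbf{Step 2: The weight.} For $\lambda\in\{a^{1/4},1\}$, define
\[
\omega=e^{-\varphi/2}=\prod_{k\in I}\big(1+\lambda s_k^{-1/2}\big),\qquad\zeta_k=\frac{\lambda s_k^{-1/2}}{1+\lambda s_k^{-1/2}},
\]
so that $R^\varphi=R-4\Delta\omega/\omega$. For small $a$ we have $\zeta_k\geq1/2$ wherever $s_k\neq r_k$. Also $|r_k|\le Cs_k$ wherever $\nabla s_k\neq0$. Evaluating $\Phi$ and its derivatives at $r_k/a$, we obtain from \eqref{curv} and \eqref{smooth} that
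\begin{align*}
R(g_a)&=R(g)+\sum_{k\in I}\Big(\frac{-2m_k\Phi\Phi''+m_k(m_k-1)(1-\Phi'^2)}{s_k^2}+O(\zeta_k)\Big),\\
-\frac{4\Delta\omega}\omega&=\sum_{k\in I}\Big(\zeta_k\,\frac{2\Phi\Phi''+(2m_k-3)\Phi'^2}{s_k^2}+O(\zeta_k)\Big).
\end{align*}
As $m_k\geq2$, the total coefficient of $s_k^{-2}$ is at least $\zeta_k-2m_k\Phi\Phi''\geq\zeta_k/2$. Hence
\begin{equation}\label{Rphi}
R^\varphi\geq R(g)+\sum_{k\in I}\zeta_k\Big(\frac1{2s_k^2}-C\Big).
\end{equation}
A summand is negative only where $s_k^2>1/(2C)$, and there $\zeta_k\le C\lambda$. So the choice $\lambda=a^{1/4}$ gives the first claim of 2. The other two claims are immediate from the formula for $\omega$.

\textbf{Step 3: The entropy.} Now take $\lambda=1$, so that \eqref{Rphi} gives $R^\varphi\geq c\rho^{-2}-C$. Set
\[
\cE(w)=\int_N\big(4|\nabla w|^2+Rw^2\big)=\int_N\big(4\omega^2|\nabla(w/\omega)|^2+R^\varphi w^2\big).
\]
Since $|R(g_a)|\le C\rho^{-2}$, we obtain the Hardy inequality
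\begin{equation}\label{hardy}
\int_N\big(|\nabla w|^2+\rho^{-2}w^2\big)\le C\Big(\cE(w)+C\int_Nw^2\Big).
\end{equation}
The function $\rho$ is uniformly Lipschitz, and $g_a$ has uniformly bounded geometry at scale $\rho$. Summing the local Sobolev inequalities over a cover of bounded overlap by balls of radius $c\rho$ shows that the left side of \eqref{hardy} controls $\|w\|^2_{2n/(n-2)}$. By Jensen's inequality, $\mu(g_a,\tau)\geq-C$ for $\tau\le\tau_0$.

Fix a small $b>0$ and let $C_na<b^2$. Choose functions $\chi_1,\chi_2$ of $\rho$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=0$ for $\rho\le b^2$, $\chi_1=1$ for $\rho\geq b$, and $|\nabla\chi_i|\le C/(\rho|\log b|)$. Let $w$ be as in 3, and put $w_i=\chi_iw$ and $q_i=\int w_i^2$. Then $q_2\le\int_{\rho\le b}w^2\le\Lambda b^{1/2}$. With $\gamma=C/|\log b|^2$, inequality \eqref{hardy} gives
\[
(1+\gamma)\cE(w)\geq\cE(w_1)+\cE(w_2)-C\gamma,
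\]
while
\[
-\int w^2\log w^2\geq-\sum_i\int w_i^2\log w_i^2-\Lambda b^{1/2}\log2.
\]
The function $w_1$ may be regarded as a function on $M$. We apply the definition of $\mu$ at scale $\tau/(1+\gamma)$ to $w_1/\sqrt{q_1}$ on $M$ and to $w_2/\sqrt{q_2}$ on $N$. Since $-q_i\log q_i\ge0$, this yields
\[
\cW(g_a,w,\tau)\geq q_1\,\mu\Big(g,\frac\tau{1+\gamma}\Big)-Cb^{1/2}-C\gamma.
\]
The function $\mu(g,\cdot)$ is continuous and tends to $0$ at $0$ \cite[\S3.1]{Per02}, so it is bounded and uniformly continuous on $(0,\tau_0]$. As $b$ is arbitrary, 3 follows.
\end{proof}

\section{The flow through singularities}

We now assemble the approximating flows, bound their curvature, and pass to the limit.

\subsection{The approximating flows}

Let $T_*=1+\frac12\max r_1(\cdot,0)^2$. For large $j$, put $t_j=T-1/j$ and $\delta_j=1/j$. Let $\Lambda_j$ be an upper bound for $\Psi$ on $\{\rho\ge\delta_j,\ t\le T_*\}$.

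The \emph{$j$th flow} is defined as follows. On $[0,t_j]$ it is the Ricci flow on $M$. At time $t_j$ we apply Lemma \ref{open} to $g(t_j)$, with $\Lambda=\Lambda_j$ and $\tau_0=j+T_*$. We take $a$ so small that $C_na<\delta_j$, that $2a^{1/4}\Lambda_j\le1/j$, and that all errors in the lemma are at most $1/j$. We then run the $\eps_j$-flow on $N$, where
\[
\eps_j<\min\big(\delta_j,\ \min\nolimits_N\rho(g_a)\big),\qquad16n^2\eps_j^{1/2}\Lambda_j\le1/j.
\]
We stop at the time $T_j$, which is the smaller of $T_*$ and the maximal existence time. Lemma \ref{grad} applies to both stages. The sets $\{\rho>\delta_j\}$ in the two stages join to form a smooth Ricci flow spacetime $\cM^j$. By \eqref{boxu}, $\max r_1^2$ decreases at rate at least $2$ until it reaches $\eps_j^2$. So $\cM^j$ is empty for $t\geq T_*-1$.

Solve $\Box\varphi=E$ on $N$ with $\varphi(t_j)=\varphi_a$. By Lemma \ref{error} and the maximum principle,
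\[
-2a^{1/4}\Psi\le\varphi\le16n^2\eps_j^{1/2}\Psi.
\]
The smooth flow satisfies $R\geq R_0$, so Lemmas \ref{scalar} and \ref{open} give
\begin{equation}\label{jbounds}
|\varphi|\le\frac1j\ \text{ on }\cM^j,\qquad\cR\geq R_0-\frac1j\ \text{ on }N,\qquad\Vol(\cM_t^j)\le e^{-R_0t}\Vol(M,g_0)+o(1).
\end{equation}

\begin{lemma}\label{jentropy}
If $w\in C_c^\infty(\cM_t^j)$, $\int w^2=1$ and $\tau\le j$, then $\cW(g(t),w,\tau)\geq\mu(g_0,t+\tau)-2/j$.
\end{lemma}

\begin{proof}
For $t\le t_j$ this is Perelman's monotonicity. Otherwise, solve the conjugate heat equation on $N$ with $v(t)=w^2$. Since $\Box\Psi\geq0$, we have $0\le\int\Psi v\le\Lambda_j$ on $[t_j,t]$. The function $Uv$ vanishes at both ends of this interval. Lemmas \ref{entropy} and \ref{open} therefore give
\[
\cW(g(t),w,\tau)\geq\cW\big(g_a,\sqrt{v(t_j)},\tau+t-t_j\big)-\frac1j\geq\mu\big(g(t_j),\tau+t-t_j\big)-\frac2j.
\]
Perelman's monotonicity on $[0,t_j]$ completes the proof.
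\end{proof}

By the argument of \cite[\S4]{Per02}, there is a $\kappa>0$, independent of $j$, with the following property. Every relatively compact ball in $\cM^j_t$ of radius $\sigma\le1$, on which $|\Rm|\le\sigma^{-2}$, has volume at least $\kappa\sigma^n$.

\subsection{Curvature estimates}

In this subsection we work on the base, in the gauge \eqref{list}. This gauge is available locally wherever $\rho>0$.

\begin{lemma}\label{local}
There are constants $c,C_0>0$, independent of $j$, with the following property. Let $(x,t)$ be a point of the $j$th flow, let $\rho_0=\rho(x,t)$, and let $0<\sigma\le\min(c\rho_0,\sqrt t)$. Suppose that $|K|\le\sigma^{-2}$ on $\{\rho\geq\rho_0-C_0\sigma\}$ during $[t-\sigma^2,t]$. Then $|\rho-\rho_0|<C_0\sigma$ on the backward parabolic ball of radius $\sigma$ about $(x,t)$, and at $(x,t)$
\[
|\nabla^lK|\le C_l\sigma^{-2-l},\qquad|\nabla^{l+1}u_k|\le C_l\sigma^{-l}\rho_0^{-1}.
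\]
\end{lemma}

\begin{proof}
Follow the ball backwards in time for as long as $\rho\geq\rho_0-C_0\sigma\geq\rho_0/2$ on it. During this time $|\nabla u_k|\le C/\rho_0$, $y(u_k)\le C/\rho_0^2$ and $|\partial_th|\le C\sigma^{-2}$. Test the second equation of \eqref{list} against a fixed cutoff function on the ball, and use volume doubling. This shows that the corresponding weighted mean of $u_k$ has time derivative at most $C/(\sigma\rho_0)$ in absolute value. So $u_k$ oscillates by at most $C\sigma/\rho_0$, with $C$ independent of $C_0$. Choosing $C_0$ large and then $c$ small, the first claim follows by continuity.

Rescale so that $\sigma=1$. The Bernstein argument for interior derivative estimates \cite{Lis08,Mul12} applies to \eqref{list}, since the additional term has order zero and all its derivatives in $u_k$ are $O(\rho_0^{-2})$. It bounds all derivatives of $K$ and $u_k$. Linear interior estimates for $u_k-u_k(x,t)$ then give the factor $\rho_0^{-1}$.
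\end{proof}

The next lemma uses the dimension of the base. We recall that a complete nonflat ancient Ricci flow on a surface, with bounded curvature and $\kappa$-noncollapsed at all scales, is a round $\mathbb S^2$ or $\mathbb{RP}^2$ \cite[\S11.3]{Per02}. A similar reduction to two dimensions is used in \cite{LS14}.

\begin{lemma}\label{curvature}
On the subset $\{\rho\geq8\delta_j\}$ of $\cM^j$ we have
\[
|\nabla^l\Rm|\le C_l\big(\rho^{-2}+(T_j-t)^{-1}\big)^{1+l/2},
\]
with $C_l$ independent of $j$. If $T_j<T_*$, then $\Sigma$ is a surface and $\Area(\Sigma,h(t))\le8\pi(T_j-t)$ for $t\in[t_j,T_j)$.
\end{lemma}

\begin{proof}
All of the flows agree with one smooth flow for $t\le T/2$. So by Lemma \ref{local} and \eqref{curv}, the first claim follows once we show that $|K|\le C(\rho^{-2}+(T_j-t)^{-1})$ on $\{\rho\geq4\delta_j\}$. Suppose this fails. Then there is a sequence of points $(x,t)$, each in the set $\{\rho\ge4\delta_j\}$ of some $j$th flow, whose values $K_0=|K|(x,t)$ and $\rho_0=\rho(x,t)$ satisfy
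\begin{equation}\label{contra}
K_0\rho_0^2\to\infty,\qquad K_0(T_j-t)\to\infty.
\end{equation}

\textbf{Step 1: The base is a small sphere.} Put $d=\min(\rho,\rho_0)-\rho_0/2$. Maximize $|K|d^2$ over the compact set of points with $\rho\geq\rho_0/2$ and time at most $t$. Denote the values of $|K|$, $d$, $\rho$ and time at a maximum point by bars. Then $\bar K\geq K_0$ and $\bar K\bar d^2\to\infty$, and eventually $\bar t\geq T/2$. Moreover $|K|\le4\bar K$ on $\{\rho\geq\bar\rho-\bar d/2\}$ up to time $\bar t$.

Set $\sigma=(4\bar K)^{-1/2}$. Since $\bar d/\sigma\to\infty$, we may apply Lemma \ref{local} any fixed number of times in succession. After rescaling by $\bar K$, the curvature and its derivatives are therefore bounded on arbitrarily large backward parabolic balls, and all derivatives of the $u_k$ tend to zero there. In particular, all of the rescaled curvatures \eqref{curv} other than $K$ tend to zero, so the noncollapsing of $\cM^j$ passes to the base.

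By Hamilton's compactness theorem \cite{Ham95}, the rescaled bases subconverge to a complete nonflat ancient Ricci flow on a surface, with bounded curvature and noncollapsed at all scales. This limit is a round $\mathbb S^2$ or $\mathbb{RP}^2$. Since the base is connected, at time $\bar t$ it is a closed surface with Euler characteristic $\chi>0$ and area at most $C/\bar K$, on which $\rho\geq\rho_0/2$. In particular, if $\bar t<t_j$, then $I$ is empty and $N=M$.

\textbf{Step 2: The base disappears.} By \eqref{list} and the Gauss--Bonnet theorem,
\begin{equation}\label{area}
\frac d{dt}\Area=-4\pi\chi+\sum_km_k\int_\Sigma|\nabla u_k|^2.
\end{equation}
By \eqref{boxu}, $\min r_k^2$ decreases at rate at most $2n$. So $|\nabla u_k|^2\le C\rho_0^{-2}$ for a time $c\rho_0^2$ after $\bar t$. As $\bar K\rho_0^2\to\infty$, the area decreases at rate at least $2\pi$ during this time. Hence $T_j\le\bar t+C/\bar K\le t+C/K_0$, which contradicts \eqref{contra}.

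\textbf{Step 3: The final time.} Fix $j$ with $T_j<T_*$. On $N\times[t_j,T_j)$ the functions $u_k$, $|\nabla u_k|$, $U$ and $E$ are bounded. If $K$ were bounded too, then Lemma \ref{local} would allow the flow to be extended. So $K$ is unbounded. Lemma \ref{entropy} shows that the flow is noncollapsed on all of $N$, with a constant depending on $j$. Step 1 then produces times tending to $T_j$ at which the area tends to zero. By \eqref{area}, the area decreases at rate at most $8\pi$, which gives the second claim.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
\textbf{Step 1: The limit.} Pass to a subsequence such that $T_j\to T'\in[T,T_*]$, and such that either $T_j<T_*$ for all $j$ or $T_j=T_*$ for all $j$.

Fix $\delta>0$. By Lemma \ref{curvature}, noncollapsing and \eqref{jbounds}, the sets $\{\rho\geq\delta,\ t\le T'-\delta\}\subset\cM^j$ have uniformly bounded geometry and volume for large $j$. Their bases are therefore covered by a bounded number of parabolic charts of a fixed size, in which $h$ and the $u_k$ have uniformly bounded derivatives. The usual proof of Cheeger--Gromov compactness (compare \cite[\S2]{KL17}), with a diagonal argument in $\delta$, gives a smooth subsequential limit $\cM$ of the form \eqref{warp}.

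We keep all of these charts, and not only those near a base point. So the sets above converge in their entirety, and the corresponding sets in $\cM$ are compact. This proves property 2. Property 1 holds because $t_j\to T$ and $\delta_j\to0$, and property 4 is the limit of Lemma \ref{jentropy}.

\textbf{Step 2: Property 3.} On $\cM^j\cap\{t>t_j\}$, the function $\varphi$ solves the heat equation and is bounded by $1/j$. So $\varphi\to0$ smoothly on compact subsets of $\{t>T\}$. Now \eqref{jbounds} gives $R\geq R_0$ and the volume bound.

It remains to prove extinction. If $T_j=T_*$, then $\cM_t$ is empty for $t$ near $T'$. Otherwise Lemma \ref{curvature} gives $\Vol(\cM_t)\le C(T'-t)$ for $T<t<T'$, which suffices if $T'>T$. If $T'=T$, the same lemma gives $\Vol(M,g(t_j))\le C(T_j-t_j)\to0$. This suffices because $e^{R_0t}\Vol(M,g(t))$ is nonincreasing.

\textbf{Step 3: Property 5.} Suppose $t_1\geq T$. The case $t_1<T$ uses only the part of the argument that takes place on $M$. Transplant the given density to $\cM^j_{t_1}$, and solve the conjugate heat equation on $N$ back to time $t_j$. Then restrict the solution to $\{\rho>\delta_j\}$, and continue solving on $M$ back to time $0$. The resulting function $v_j\geq0$ solves the conjugate heat equation on $\cM^j$.

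Integrating \eqref{barrier} against $v_j$ gives, for $0<\alpha<m_k-1$,
\begin{equation}\label{tight}
\sup_t\int r_k^{-\alpha}v_j\,dV+\int_0^{t_1}\!\!\int y(u_k)\,r_k^{-\alpha}v_j\,dV\,dt\le C_\alpha,
\end{equation}
uniformly in $j$. On $M$, one first composes the barrier with an increasing concave function that is eventually constant, and then removes this truncation. The restriction at time $t_j$ only decreases the integrals. By \eqref{tight}, the mass in $\{\rho\le\delta\}$ is at most $C\delta^{1/2}$ at every time. In particular, the mass lost at time $t_j$ tends to zero.

By local parabolic estimates, $v_j$ subconverges to a solution $v$ on $\cM$ with the given final value. It follows that $v$ has mass one on every slice. The bound for $\rho^{-q}$ follows from \eqref{tight} and Fatou's lemma.

Finally, we use Lemma \ref{scalar} on $N$, the equation $\Box R=2|\Ric|^2$ on $M$, and the inequality $\cR\geq R(g(t_j))-1/j$ at time $t_j$. Together they give
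\[
2\int_0^{t_j}\!\!\int_M|\Ric|^2v_j+2\int_{t_j}^{t_1}\!\!\int_N|S+\nabla^2\varphi|^2v_j\le\int_N\Big(\cR-R_0+\frac1j\Big)v_j\,\Big|_{t=t_1}.
\]
The right side is bounded, because $\int(2\Delta\varphi-|\nabla\varphi|^2)v_j\le2\int\varphi\,\Delta v_j\to0$ at time $t_1$. Fatou's lemma gives the bound for $|\Ric|^2$.
\end{proof}

\section{The curvature in dimension four}

In this section we prove Theorem \ref{four}. If the base is a curve, then $F$ has constant curvature, so the Weyl tensor vanishes and property 5 suffices. We may therefore assume that $g=h+r^2g_{\mathbb S^2}$ over a surface. By averaging, we may also assume that $v$ is constant on the fibres. Double integrals are taken over $\{t\le t_1\}$, where $|\nabla^l\Rm|\le C_lr^{-2-l}$.

Put $B=-\nabla_h^2r/r$ and $L=(1-|\nabla r|^2)/r^2$. The Ricci tensor is $Kh+2B$ on the base, and has the eigenvalue $L+\tr B$ on the fibre. Hence
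\begin{equation}\label{BL}
B=-\tfrac12Lh+O(|\Ric|),\qquad K=L+O(|\Ric|),
\end{equation}
and it suffices to show that $\iint L^2v<\infty$.

We use the function $\fm=r^3L=r(1-|\nabla r|^2)$, which is twice the Hawking mass of the fibre. We have $\Box r=-(1+|\nabla r|^2)/r$, and Bochner's formula gives
\[
\Box|\nabla r|^2=-2r^2|B|^2+2L|\nabla r|^2+4B(\nabla r,\nabla r).
\]
Consequently,
\[
\nabla\fm=r^2(L+2B)\nabla r,\qquad\Box\fm=2r^3|B|^2-8rB(\nabla r,\nabla r)-rL(1+3|\nabla r|^2).
\]
Both expressions vanish when $B=-Lh/2$. Since $r^2|\Rm|\le C$, \eqref{BL} gives
\begin{equation}\label{mass}
|\fm|\le Cr,\qquad|\nabla\fm|\le Cr^2|\Ric|,\qquad|\Box\fm|\le Cr|\Ric|.
\end{equation}

\begin{lemma}\label{bad}
The set $Z=\{|\nabla r|^2<1/2\}$ satisfies $\iint_Zr^{-4}v<\infty$.
\end{lemma}

\begin{proof}
We claim that there is a constant $D$ with the following property. If $(x,t)\in Z$ and $s=r(x,t)\le1/D$, then some path in $\cM_t$ of length at most $Ds$, along which $r\geq s/D$, joins $x$ to a point $x'$ with $|\Ric|\geq s^{-2}/D$.

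Otherwise, rescaling a sequence of counterexamples by $s^{-2}$ gives a connected Ricci-flat warped product that can be incomplete only where $r\to0$. By \eqref{mass}, $\fm$ is constant on this limit, and $\fm\geq1/2$ at the base point. Thus $r\geq\fm\geq1/2$, and the limit is complete. It satisfies
\[
|\nabla r|^2=1-\frac\fm r,\qquad\nabla_h^2r=\frac{\fm}{2r^2}h,
\]
so it is the Riemannian Schwarzschild metric. This metric has curvature $O(r^{-3})$ and cubic volume growth, which contradicts noncollapsing. The claim follows.

It is enough to consider points of $Z$ where $s$ is small. These lie in $\{t\geq T/2\}$, and near them we may extend $v$ by zero to times after $t_1$. By the derivative estimates, $|\Ric|\geq s^{-2}/(2D)$ on a backward parabolic ball of radius $cs$ about $(x',t)$. Let $P'$ be its earlier half, and let $P$ be the two-sided parabolic ball of radius $cs/4$ about $(x,t)$. The geometry along the path is bounded at scale $s$, so the parabolic Harnack inequality gives $\sup_Pv\le C\inf_{P'}v$. Hence
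\[
\iint_Pr^{-4}v\le C\iint_{P'}|\Ric|^2v.
\]
Cover the points under consideration by such sets $P$ with bounded overlap. Each $P'$ is at bounded distance from its $P$ in the metric $r^{-2}g+r^{-4}dt^2$, which has bounded geometry. So the sets $P'$ also have bounded overlap, and the lemma follows from property 5.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
Fix $\delta>0$ and write $u=\log r$. Choose a smooth function $\beta(u)$ with $0\le\beta'\le1/4$, equal to $4$ for $r\geq\delta$ and to $5/2$ for small $r$. Define $G(u)$ by $G'=-\beta G$ and $G=r^{-4}$ for $r\geq\delta$. Then $G\le r^{-4}$, and
\[
\Box G=\big(\beta-(\beta^2-\beta')|\nabla r|^2\big)r^{-2}G.
\]
The bracket is at most $4$ everywhere, and at most $-1/2$ outside $Z$. By \eqref{mass},
\begin{align*}
\Box(\fm^2G)&\le\fm^2\,\Box G+Cr^4G\,|L|\,|\Ric|\\
&\le-\tfrac14r^4GL^2+C|\Ric|^2+Cr^{-4}\mathbf 1_Z,
\end{align*}
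with $C$ independent of $\delta$.

We integrate this against $v$, using a cutoff function of $r$ that passes from $0$ to $1$ on $\{\delta'\le r\le2\delta'\}$. For fixed $\delta$ and small $r$, we have $\fm^2G=O(r^{-1/2})$ and $\nabla(\fm^2G)=O(r^{-3/2})$. The cutoff therefore contributes at most $C_\delta\iint_{r\le2\delta'}r^{-5/2}v$, which tends to zero with $\delta'$ by property 5. At time $0$, the function $\fm^2G\le r^2L^2$ is bounded. Thus
\[
\frac14\iint_{r\geq\delta}L^2v\le C+C\iint|\Ric|^2v+C\iint_Zr^{-4}v.
\]
The right side is finite by Lemma \ref{bad} and does not depend on $\delta$. Letting $\delta\to0$ completes the proof.
\end{proof}

\end{document}
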